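\documentclass[onecolumn,journal]{IEEEtran}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[noadjust]{cite}
\newtheoremstyle{mythm}{3pt}{3pt}{}{16pt}{\bfseries}{:}{.5em}{}
\theoremstyle{mythm}
\newtheorem{theorem}{Theorem}
\newtheorem{example}{Example}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\PGL}{PGL}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\spn}[1]{\langle #1\rangle}

\begin{document}

\title{Maximally Recoverable Codes over Fields of Polynomial Size Need Large Subfields}
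\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which finite fields admit long maximally recoverable (partial MDS) codes of fixed locality $r\geq 2$. If such a code has dimension $k$, at least polylogarithmically many global parities, and a field of size polynomial in $k$, then the field is an extension of degree at least $r$ of a subfield with at least $k^{1-o(1)}$ elements. Hence, at constant rate, linearized Reed-Solomon codes attain the largest possible length over every field $\F_q$, up to a factor $q^{o(1)}$. In particular, over prime fields the field size must be superpolynomial, already for locality two.
\end{abstract}

\section{Introduction}

\IEEEPARstart{L}{ocally} repairable codes allow a storage system to rebuild a failed node from a few other nodes~\cite{GHSY,PKLK}. In the standard layout, the $n$ code symbols form $m$ repair sets of size $r+\delta-1$. Each repair set has $\delta-1$ local parities, and there are $h$ global parities. A code that corrects every erasure pattern this layout permits is called \emph{maximally recoverable} (MR), or partial MDS~\cite{BHH,GHJY}. The central question is over which fields these codes exist.

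For MDS codes, any field of size at least $n$ will do. For MR codes, after a series of constructions including~\cite{GHJY,GYBS,GJX}, the best general results come from linearized Reed-Solomon codes. Mart\'inez-Pe\~nas and Kschischang~\cite{MPK} need an extension of degree at least $r$ of a field with about $\max\{m,r+\delta\}$ elements. Cai, Miao, Schwartz, and Tang~\cite{CMST}, and independently Gopi and Guruswami~\cite{GG}, showed that degree $h$ also suffices. This meets the lower bound of Gopi, Guruswami, and Yekhanin~\cite{GGY} when $r=\Theta(\sqrt n)$ and $h\leq\delta+1$ are constants. For fixed $r$ and $\delta$, however, that lower bound is only linear in $n$, and it does not distinguish between fields of similar size. A recent survey is~\cite{BG}.

Thus, every known construction whose field size stays polynomial as $h$ grows relies on a large subfield, and it is natural to ask whether this is an artifact of the method. We prove that it is not. If $r\geq2$ is fixed, the dimension is $k$, $h=(\log k)^{\omega(1)}$, and $q=k^{O(1)}$, then $\F_q$ has a subfield $\F_{q_0}$ with
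\[
q_0\geq k^{1-o(1)}\qquad\text{and}\qquad [\F_q:\F_{q_0}]\geq r .
\]
At constant rate this is the requirement of~\cite{MPK}, up to the $o(1)$ term. For instance, with $r=\delta=2$ there are MR codes of length $\Theta(p)$ over $\F_{p^2}$, but over $\F_p$ the length at a fixed rate below $2/3$ is $p^{o(1)}$. Table~\ref{tab} gives a comparison.

\begin{table}[ht]
\caption{Field size of MR codes with fixed $r,\delta\geq2$ and dimension $\Theta(n)$}
\label{tab}
\centering
\begin{tabular}{|c|c|c|c|c|}
\hline
$h$ & Fields & Condition & Type & Ref.\\
\hline\hline
constant & suitable & $q=\Theta(n^h)$ & sufficient & \cite{CMST,GG}\\ \hline
any & all & degree $\geq r$ over a subfield of size $>m$ & sufficient & \cite{MPK}\\ \hline
constant, $\geq2$ & all & $q=\Omega(n)$ & necessary & \cite{GGY}\\ \hline
$(\log n)^{\omega(1)}$ & $q=n^{O(1)}$ & degree $\geq r$ over a subfield of size $\geq m^{1-o(1)}$ & necessary & Theorem~\ref{thm}\\ \hline
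$(\log n)^{\omega(1)}$ & $q$ or $\log_2q$ prime & $q=n^{\omega(1)}$ & necessary & Corollary~\ref{cor:prime}\\ \hline
\end{tabular}
\end{table}

As in~\cite{GGY}, we turn a parity-check matrix into a configuration of projective points. We then study all the projections of this configuration from its own points. An entropy argument yields a set of points together with very many linear maps that send it into one set of about the same size. We show that these maps induce many approximate symmetries of a small subset of a low-dimensional projective space. Theorems on growth in linear groups then produce the subfield.

Several steps adapt known methods. The conditioning in Lemma~\ref{lem:model} is the pinning argument of~\cite{Mon,RT}. Lemma~\ref{lem:kappa} is an analogue, in growing dimension, of the container theorems for arcs~\cite{RW,CLNZ}, and it uses a random hyperplane as in~\cite{GGY}. Lemma~\ref{lem:exp} follows the asymmetric Balog-Szemer\'edi-Gowers argument~\cite{TV}, in the spirit of~\cite{Bou,Mur}. Section~\ref{sec:nothin} ends with the polynomial method for joints~\cite{KSS,Qui}.

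Section~\ref{sec:prelim} collects definitions and quoted results. Section~\ref{sec:main} proves the bound, and Section~\ref{sec:concl} discusses what remains open.

\section{Preliminaries}\label{sec:prelim}

\begin{definition}[\cite{BHH,GHJY}]
Let $n=m(r+\delta-1)$ and $k=mr-h$. An $[n,k]_q$ linear code is an \emph{$(n,r,h,\delta,q)$-MR code} if its coordinates are partitioned into $m$ repair sets of size $r+\delta-1$, its restriction to each repair set has distance at least $\delta$, and deleting any $\delta-1$ coordinates from every repair set leaves an $[mr,k]$ MDS code.
\end{definition}

\begin{lemma}[\cite{MPK}]\label{lem:mpk}
If $\F_q$ has degree at least $r$ over a subfield of size greater than $\max\{m,r+\delta-1\}$, then $(n,r,h,\delta,q)$-MR codes exist for all $0\leq h<mr$.
\end{lemma}

Points and lines are subspaces of dimensions one and two, and $\spn{\cdot}$ denotes the span. An \emph{arc} in a $d$-dimensional space is a set of points of which any $d$ or fewer are independent. The image of a measure $\alpha$ under a map $g$ is $g_*\alpha$. Distances between distributions are in total variation.

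We argue along a sequence in which $m\to\infty$ and $q=m^{O(1)}$, and we pass to subsequences freely. We write $x\lesssim y$ for $x\leq m^{o(1)}y$. Such estimates are uniform over the objects considered for a given $m$. The word \emph{most} means all but a set of measure $o(1)$. We often use that a statement valid for every fixed $\zeta>0$ remains valid when $\zeta\to0$ slowly enough.

\subsection{Growth in Projective Linear Groups}

Fix $s\geq2$ and let $G=\PGL_s(\F_q)$. A \emph{hypersurface} is the zero set of a nonzero form in the matrix entries. A subgroup of $G$ is \emph{dense} if the least degree of a hypersurface containing it tends to infinity. A probability measure on $G$ is \emph{diffuse} if for every fixed $M$ there is $c>0$ such that, for large $m$, all hypersurfaces of degree at most $M$ have measure at most $m^{-c}$. An \emph{approximate group} is a symmetric set $A\ni1$ such that $AA$ is covered by $m^{o(1)}$ translates of $A$.

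\begin{lemma}\label{lem:cited}
The following hold.
\begin{enumerate}
\item (\cite{Tao}) If $g^{-1}g'$ lies in a set of size $\lesssim|S|$ for $\gtrsim|S|^2$ pairs $g,g'\in S\subseteq G$, then some approximate group $A$ with $|A|\lesssim|S|$ has a left translate containing $\gtrsim|S|$ elements of $S$.
\item (\cite{BGT}, see also~\cite{Hel,PS}) If an approximate group $A$ with $|A|\geq m^{\Omega(1)}$ generates a dense subgroup $H$, then $|H|\lesssim|A|$.
\item (\cite[Thms.~0.5 and 4.2]{LP}) A dense subgroup $H$ is conjugate over $\overline{\F}_q$ to a group between $\mathrm{PSL}_s(q_0)$ and $\PGL_s(q_0)$, or between $\mathrm{PSU}_s(q_0)$ and $\mathrm{PGU}_s(q_0)$, for a power $q_0$ of the characteristic. We have $|H|=\Theta(q_0^{s^2-1})$, and every $\rho$-dimensional linear space of matrices represents $O(q_0^{\rho-1})$ elements of $H$.
\end{enumerate}
\end{lemma}

By the last estimate, every orbit of $H$ on points has size $\Omega(q_0^{s-1})$. For $s=2$, every orbit on pairs of distinct points has size $\Omega(q_0^2)$. Moreover, $\F_{q_0}$ is a subfield of $\F_q$. Indeed, $H$ contains conjugates of $\mathrm{diag}(x,x^{-1},1,\dots,1)$ for all $x\in\F_{q_0}^*$. On these, the $\F_q$-valued class function $\tr(g)\tr(g^{-1})$ takes at least $(q_0-1)/4>\sqrt{q_0}$ values of $\F_{q_0}$.

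\begin{lemma}\label{lem:exp}
Let $G$ act on a finite set carrying measures $\alpha,\beta$ of mass at most $1$. Let $\sigma$ be diffuse, and suppose that $\sum_x\min\{g_*\alpha(x),\beta(x)\}\gtrsim1$ for all $g\in\supp\sigma$. Then some dense subgroup $H$ has a coset of $\sigma$-measure $\gtrsim1$, and an orbit $O$ with $|O\cap\supp\beta|\gtrsim|O|$.
\end{lemma}
\begin{IEEEproof}
Put $\xi=\sqrt\beta$, $\eta_0=\sqrt\alpha$, and $\eta_j=\xi$ for $j\geq1$. Let $S_0^{-1}$ be a set of measure $\gtrsim1$ on which $\sigma$ is constant up to a factor of $2$. Then $\spn{g\xi,\eta_0}\gtrsim1$ for $g\in S_0$, where the brackets denote the inner product. Suppose that $\spn{g\xi,\eta_j}\gtrsim1$ on $S_j$. By Cauchy-Schwarz, $\spn{g^{-1}g'\xi,\xi}\gtrsim1$ for $\gtrsim|S_j|^2$ pairs in $S_j$. Sort the resulting quotients $g^{-1}g'$ dyadically by their number of representations, and let $S_{j+1}$ be a class accounting for $\gtrsim|S_j|^2$ pairs.

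Iterate a slowly growing number of times. As $|G|=m^{O(1)}$, some $j$ has $|S_{j+1}|\lesssim|S_j|$. Let $A$ be given by Lemma~\ref{lem:cited}-1) for $S_j$, and let $H$ be the group it generates. If a left coset of $H$ contains a fraction $\gtrsim1$ of $S_{i+1}$, then by averaging over $g$, some left coset contains such a fraction of $S_i$. Descending to $S_0$, a coset of $H$ has $\sigma$-measure $\gtrsim1$. Since $\sigma$ is diffuse, $H$ is dense and $|A|\gtrsim|S_j|\gtrsim|S_0|\geq m^{\Omega(1)}$. Hence $|H|\lesssim|S_j|$, so $S_j$ fills a fraction $\gtrsim1$ of a coset, and $\|\E_{g\in H}\,g\xi\|\gtrsim1$. The square of this norm is at most $\max_O|O\cap\supp\beta|/|O|$.
\end{IEEEproof}

\section{The Subfield Bound}\label{sec:main}

\begin{theorem}\label{thm}
For all integers $r\geq2$, $C\geq1$ and every $\varepsilon>0$, there is $C'$ with the following property. If an $(n,r,h,\delta,q)$-MR code with $\delta\geq2$ has sufficiently large dimension $k$, and
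\[
h\geq(\log k)^{C'},\qquad q\leq k^C,
\]
then $\F_q$ has a subfield $\F_{q_0}$ with $q_0\geq k^{1-\varepsilon}$ and $[\F_q:\F_{q_0}]\geq r$.
\end{theorem}

The proof occupies Sections~\ref{sec:conf}--\ref{sec:thin}.

\subsection{Configurations}\label{sec:conf}

A \emph{frame} is a tuple of vectors $B=(p_0,\dots,p_r)$, taken up to translation. A \emph{face of order $f$} is the span of the differences among $f+1$ of these vectors. Faces of orders $1$, $2$, and $r$ are called \emph{marked points}, \emph{marked lines}, and the \emph{span} of $B$. We put $v_i=p_i-p_{i-1}$ with indices modulo $r+1$, so that $v_0+\dots+v_r=0$. A list of frames in a $d$-dimensional space is a \emph{configuration} if faces from distinct frames, of total order at most $d$, always span a space whose dimension is that total order. Each marked line then has three marked points. Each marked point lies on $r-1$ marked lines, which generate the span of its frame. Choosing one marked point from each frame gives an arc.

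Given an MR code, delete $\delta-2$ coordinates from each repair set and scale the coordinates so that the local checks are all-one vectors. The columns of the $h$ global checks on a repair set form a frame in $\F_q^h$. Nonempty erasure sets $E_i$ with $\sum_i(|E_i|-1)\leq h$ are correctable, which says that these frames form a configuration. Taking the quotient by a face and discarding its frame gives a configuration again, so we may decrease $h$.

Assume that Theorem~\ref{thm} fails. After increasing $C$ and decreasing $\varepsilon$ below $1/4$, we get configurations of $m=\lceil k/r\rceil\to\infty$ frames in $\F_q^h$ with
\begin{equation}\label{eq:ass}
q\leq m^C,\qquad h\lesssim1,\qquad \frac{\log h}{\log\log m}\to\infty,\qquad q\leq q_*^{\,r-1}.
\end{equation}
Here $q_*$ is the least size of a subfield with at least $m^{1-\varepsilon}$ elements. It exists because projecting an arc from $h-2$ of its points gives $q\geq m-h$. We fix $\gamma=\varepsilon/(20C)$ and a constant $t$ that is large in terms of $r$, $C$, and $\gamma$.

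The next two lemmas show that projections from an arc are nearly injective.

\begin{lemma}\label{lem:amb}
Fix $j,l\geq1$ and $f\in\{1,2\}$. Let $A$ be an arc in a space of dimension at least $5jl$, and let $Y$ be a set of $f$-dimensional subspaces. Call $(a,x)\in A^j\times Y$ \emph{ambiguous} if $x\cap\spn a=0$ and $x+\spn a=x'+\spn a$ for some $x'\in Y\setminus\{x\}$. There are $O(|A|^{j-1}|Y|^{1+1/l})$ ambiguous pairs.
\end{lemma}
\begin{IEEEproof}
In an ambiguous pair, $x'$ is the graph of a nonzero linear map $x\to\spn a$. Call this a \emph{step} from $x$ to $x'$. Its \emph{support} is the least subset of $a$ whose span contains the image of the map. Let $R=\lceil6jl|Y|^{1/l}\rceil$.

Suppose that each member of a nonempty $Y'\subseteq Y$ has $R$ steps within $Y'$ with disjoint supports. Using these steps, at least $(R-jl)^l$ walks $x_0,\dots,x_l$ from a fixed $x_0$ have pairwise disjoint supports. The endpoint $x_l$ is the graph of a map whose support is the union of these supports, and whose image lies in $x_0+x_l$. For fixed $x_l$, all such images lie in the span of at most four of their vectors. Any $5jl$ points of $A$ are independent, so all the supports lie in one set of size $4jl$. Thus $(R-jl)^l\leq|Y|(4jl)^l$, which is false.

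So every nonempty $Y'$ has a member whose supports all meet one set of size $jR$. This member is in at most $j^2R|A|^{j-1}$ pairs that are ambiguous within $Y'$. Delete such members one at a time. For each $a$, all but one of the members with a given value of $x+\spn a$ are still ambiguous when deleted. The total is therefore at most $2j^2R|A|^{j-1}|Y|$.
\end{IEEEproof}

\begin{lemma}\label{lem:fib}
Let $A$ be an arc of size $\gtrsim m$ in $\F_q^d$, where $d\lesssim1$ and $d\to\infty$. Let $a$ consist of at most $d-t$ independent uniform samples from $A$.
\begin{enumerate}
\item Let $S$ be a subspace of dimension at most $w$, and let $wj\leq t$. The probability that the samples are distinct and some vector of $S\cap\spn a$ involves at least $j$ of them is $\lesssim m^{-j}$.
\item Let $\lambda$ be a measure of mass at most $1$ on points, or on lines, with atoms at most $1/N$, where $1\leq N\leq m^{3C}$. The set of $x$ with $x\cap\spn a=0$ and $\lambda\{x':x'+\spn a=x+\spn a\}>d^t/N$ has expected measure at most $m^{-1/3}$.
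\end{enumerate}
\end{lemma}
\begin{IEEEproof}
1) Fix $j$ positions and the samples outside them. Consider all ways to fill these positions so that some vector of $S$ involves all $j$ of them. The vectors that arise are spanned by $w$ among them. Any $d$ points of $A$ are independent, so all fillings use points from one set of size $wj$. The probability is at most $(dwj/|A|)^j$.

2) Let $j=6C+2$. By 1), applied to $S=x+x'$, the $x'$ whose step from $x$ has support larger than $j$ have total measure at most $1/N$, except with probability $\lesssim1/m$. Next, for $a'\in A^j$, call $(a',x)$ rich if the $x'\neq x$ that can be reached from $x$ by a step supported in $a'$ have measure at least $1/N$. Form $Y$ by including each $x$ independently with probability $N\lambda(x)$. A rich pair is ambiguous with probability at least $N\lambda(x)/2$. By Lemma~\ref{lem:amb} with $l=6C$, rich pairs have measure $O(N^{1/l}/|A|)\lesssim m^{-1/2}$. Sum over the at most $d^j$ choices of positions.
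\end{IEEEproof}

\subsection{A Stationary Model}

\begin{lemma}\label{lem:model}
There are $d$ with $\log^5m\leq d\lesssim1$, a random configuration $\mathbf X$ of at least $m/2$ frames in $V=\F_q^d$, and a set $\mathcal N$ of at most $2^{\sqrt d}$ measures, with the following properties. Let $\Lambda$ be the law of a uniform frame of $\mathbf X$, and $\mu$ the law of a uniform marked point of that frame.
\begin{enumerate}
\item The joint law of $d^2$ independent uniform frames of $\mathbf X$ is within $d^{-2}$ of the product measure $\Lambda^{d^2}$.
\item Each $\nu\in\mathcal N$ is the law of a uniform frame of a random configuration of at least $m/2$ frames in $\F_q^t$.
\item For most $\by\sim\mu^{d-t}$ there are $\nu\in\mathcal N$ and a surjection $P:V\to\F_q^t$ with kernel $\spn\by$, such that $P_*\Lambda(PB)\lesssim\nu(PB)$ for most $B\sim\Lambda$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
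Choose random marked points $x_1,\dots,x_{h-t}$ from distinct frames. Let $\pi_d:\F_q^h\to\F_q^d$ have kernel $\spn{x_1,\dots,x_{h-d}}$ and depend only on these points. Let $B,B_1,B_2,\dots$ be independent uniform samples from the remaining frames. Put $\Xi_{d,R}=(\pi_dB_i)_{i\leq R}$, and let $\sH_d(R)=\sH(\pi_dB\mid\Xi_{d,R})$ be the conditional entropy. It is nonincreasing in $R$ and at most $rd\log q$. By~\eqref{eq:ass} and the pigeonhole principle, we can choose $d\in[\log^5m,h]$, and then $R\in[d,d^{13}]$, with
\[
\sH_t(d^{1/4})-\sH_t(d^{20})=o(\log m),\qquad \sH_d(R)-\sH_d(R+d^2)\leq d^{-9}.
\]
Let $\mathbf X$ be the image of the remaining frames under $\pi_d$, conditioned on $\Xi=\Xi_{d,R}$. By the chain rule, the divergence between the two laws in 1) has mean at most $d^{-7}$. Pinsker's inequality gives 1) for most $\Xi$. Let $\nu$ be the law of $\pi_tB$ given $\Xi_{t,d^{1/4}}$, and let $\mathcal N$ be the set of its possible values. This gives 2).

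Write $\pi_t=P\pi_d$, and let $\rho$ be the law of $\pi_tB$ given $(\Xi,P)$. This pair determines $\Xi_{t,d^{1/4}}$ and has entropy at most $d^{15}$. Hence
\[
d^{20}\,\sH_t(d^{20})\leq\sH(\Xi_{t,d^{20}})\leq d^{15}+d^{20}\,\sH(\pi_tB\mid\Xi,P),
\]
so the divergence of $\rho$ from $\nu$ has mean $o(\log m)$. By Markov's inequality, $P_*\Lambda(\pi_tB)\lesssim\rho(\pi_tB)\lesssim\nu(\pi_tB)$ with probability $1-o(1)$.

For most $\Xi$, the points $\pi_dx_i$ that span $\ker P$, together with $d^2/2$ further frames, are within $o(1)$ of $\mu^{d-t}\times\Lambda^{d^2/2}$. So, under the product measure, with probability $1-o(1)$ some pair $(P,\nu)$ satisfies the inequality for most of the sampled frames. Each $\by$ has at most $q^{t^2}2^{\sqrt d}$ candidate pairs. Hoeffding's inequality and a union bound now give 3). Fix a suitable $\Xi$.
\end{IEEEproof}

Every proper subspace of $V$ has $\mu$-measure $\lesssim1/m$, since $\mu$ is a mixture of uniform measures on arcs. Nevertheless, $\mu$ is concentrated on few points.

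\begin{lemma}\label{lem:kappa}
Most $x\sim\mu$ satisfy $\mu(x)\gtrsim1/q$.
\end{lemma}
\begin{IEEEproof}
Otherwise, conditioning $\mu$ on a set of measure $\Omega(1)$ gives a measure $\lambda$ with atoms at most $1/N$, where $N=qm^c$ and $c\in(0,1)$ is fixed. Keep the first $2d$ of $d^2$ samples that fall in this set. By Lemma~\ref{lem:model}-1), $\lambda^{2d}$ is within $O(d^{-2})$ of sampling from a random arc of size $\gtrsim m$. Thus, most $2d$-tuples are arcs. Applying Lemma~\ref{lem:fib}-2) to each sample in turn, most $(d-t)$-tuples span a subspace of $\lambda$-measure at most $d^{t+1}/N$.

For a uniform linear form $\psi$, the variable $\lambda(\ker\psi)$ has mean $1/q$ and variance at most $1/(qN)$. So most forms are nonzero and satisfy $\lambda(\ker\psi)\geq(1-1/d)/q$. Choose such a form uniformly, and then sample $y_1,\dots,y_d$ from $\lambda$ conditioned on $\ker\psi$. Let $\tau$ be their law. The marginal of $\tau$ on a set $I$ of positions has density at most $8q^{e(I)}$ with respect to $\lambda^I$, where $e(I)=|I|-\dim\spn{y_i:i\in I}$.

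Consider the first independent prefix of length at most $d-t$ whose span has measure above $d^{t+1}/N$. By the density bound, such a prefix exists with $\tau$-probability $o(1)$. Before it occurs, each new sample falls in the current span with probability at most $2qd^{t+1}/N$. So $y_1,\dots,y_{d-t}$ are independent with probability $1-o(1)$. A random set of $t$ positions avoids a given set of size at most $d/(2t)$ with probability at least $1/2$. By symmetry, $\tau$-most tuples therefore have rank at least $d-t$ and no dependent subset of size at most $d/(2t)$. Let $w$ be the density of $\tau$ restricted to these tuples. Counting linear relations, they satisfy $\E_Iq^{e(I)}\leq1+q^t2^{-d/(2t)}\leq2$ for a uniform subset $I$.

Now sample $y_{i,0},y_{i,1}\sim\lambda$ for $i\leq d$, and let $Z$ be the average of $w(y_{1,b_1},\dots,y_{d,b_d})$ over $b\in\{0,1\}^d$. Then $\E Z\geq1/2$ and $\E Z^2\leq\E[w\cdot8\E_Iq^{e(I)}]\leq16$. So with probability at least $1/64$, some $d$ of the $2d$ samples lie in a hyperplane, a contradiction.
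\end{IEEEproof}

We may assume that the law of $-\log_m\mu(x)$ converges. Let $\kappa$ be the largest point in the support of the limit. Then
\begin{equation}\label{eq:kappa}
1\leq\kappa\leq C,\qquad m^\kappa\lesssim q .
\end{equation}
Most of $\mu$ lies on a set $\Sigma$ of points with $\mu(x)\gtrsim m^{-\kappa}$. We fix a subset of $\Sigma$ of measure at least $1/\log\log m$ on which $\mu(x)\lesssim m^{-\kappa}$, and call its points \emph{light}.

For $\nu\in\mathcal N$, let $Y$ be the set of points that have probability at least $m^{-\kappa-o(1)}$ of being a uniform marked point of a $\nu$-frame, with a slowly decaying $o(1)$. Since this law is a mixture of uniform measures on arcs,
\begin{equation}\label{eq:Y}
|Y|\lesssim m^\kappa,\qquad |Y\cap S|\lesssim m^{\kappa-1}\quad\text{for every proper subspace }S .
\end{equation}
Apply Lemma~\ref{lem:amb} to these arcs with $j=f=1$ and $l\geq C/\gamma$. It shows that $\lesssim m^{2\kappa-1+\gamma}$ pairs in $Y$ are collinear with a third point of $Y$. Hence, for $Z\geq3$,
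\begin{equation}\label{eq:lines}
\#\{\text{lines }\ell:|Y\cap\ell|\geq Z\}\lesssim m^{2\kappa-1+\gamma}/Z^2 .
\end{equation}
Below, expressions such as $\Lambda(a,b\mid\ell)$ denote conditional laws of faces in specified positions of a frame.

\begin{lemma}\label{lem:adm}
Most $\by\sim\mu^{d-t}$, with $P$ and $\nu$ from Lemma~\ref{lem:model}, have the following properties.
\begin{enumerate}
\item[(A1)] If $y_i$ is light, then the light points in $\spn\by\setminus\spn{y_j:j\neq i}$ have measure $\lesssim m^{-\kappa}$.
\item[(A2)] If $w^2(C+1)\leq t$, then every vector of $\ker P$ in the span of $w$ points of $\Sigma$ lies in the span of $w(C+1)$ points of $\by$.
\item[(A3)] With probability $1-o(1)$, $d^2/2$ samples from $\Lambda$ form a configuration together with $\by$, where the $y_i$ count as faces of further distinct frames.
\item[(A4)] Most frames $B$ belong to a set of \emph{good} frames, which satisfy the following. The map $P$ is injective on the span of $B$. The marked points of $B$ lie in $\Sigma$, and their images lie in $Y$. Also, $P_*\Lambda(PB)\lesssim\nu(PB)$, and $\Lambda(a,b\mid\ell)\lesssim\nu(Pa,Pb\mid P\ell)$ for marked points $a,b$ on a marked line $\ell$ of $B$.
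\item[(A5)] Let $V_u$ be the quotient of $V$ by all but $u$ points of $\by$, and let $S\subseteq V_u$ have dimension less than $u/r$. The good frames whose span does not embed in $V_u/S$ have measure $\lesssim1/m$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
By Lemma~\ref{lem:model}-1), we may regard $\by$ as sampled from an arc of $\mathbf X$. This gives (A3). Lemma~\ref{lem:fib}-2) gives (A1). Lemma~\ref{lem:fib}-1) and a union bound over $\Sigma^w$ give (A2).

The inequality $P_*\Lambda\lesssim\nu$ passes to any fixed marginal, for most frames. This gives (A4), once we know that $\nu(P\ell)\lesssim\Lambda(\ell)$ for most $\ell$. Most lines have $\Lambda(\ell)\geq m^{-3C}$. Split their law into $O(\log m)$ parts $\lambda$, each with atoms equal up to a factor of $2$. For most $\ell$, the part containing $\ell$ satisfies $\nu(P\ell)\lesssim P_*\lambda(P\ell)$ by Markov's inequality, and $P_*\lambda(P\ell)\lesssim\Lambda(\ell)$ by Lemma~\ref{lem:fib}-2).

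For (A5), let $\Lambda_\by$ be the law of a further frame of $\mathbf X$, given that $\by$ was sampled from distinct frames. For most $\by$ it is within $o(1)$ of $\Lambda$, so we may require $\Lambda(B)\leq2\Lambda_\by(B)$ of good frames. In each configuration containing $\by$, at most $d+\dim S$ frames fail to embed.
\end{IEEEproof}

\subsection{Large Families of Projections}

Fix the most frequent $\nu$. Call $\by$ \emph{admissible} if it satisfies Lemma~\ref{lem:adm} with this $\nu$, and identify it with its map $P$. A \emph{family of order $u$} is a set $\cF$ of admissible tuples that agree outside $u$ specified positions and are light in these positions. The points in these positions are called \emph{free}. The maps of $\cF$ are defined on the quotient $V_u$ by the other points, and $\dim V_u=u+t$. The family is \emph{large} if $u\to\infty$ and $\mu^u(\cF)\geq m^{-o(u)}$.

Admissible tuples have measure at least $2^{-\sqrt d-1}$, and we may assume that each has at least $d/(2\log\log m)$ light entries. So a large family exists. By (A1),
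\begin{equation}\label{eq:many}
\text{a large family of order $u$ contains at least $m^{\kappa u-o(u)}$ distinct maps.}
\end{equation}
By averaging, we can pass to a large subfamily in three ways.
\begin{enumerate}
\item[(R1)] We can fix any label that takes $m^{o(u)}$ values.
\item[(R2)] If each member selects $u'=\Omega(u)$ free points, we can fix their positions and the other points, to get a family of order $u'$.
\item[(R3)] If, for each member, a $\Lambda$-random sequence of frames has some property with probability $m^{-o(u)}$, we can fix one sequence that works for all members.
\end{enumerate}

Let $L\ni P$ be a linear space of maps $V_u\to\F_q^t$. For a set $J$ of free points of $P$ and a sequence $S$ of faces, put
\[
L(J)=\{Q\in L:Qy=0\text{ for all free }y\notin J\},\qquad
L(J,S)=\{Q\in L(J):Q|_F\in\spn{P|_F}\text{ for all }F\in S\}.
\]
Call a set of frames \emph{fat} if its measure is $d^{-o(1)}$. By (A3) and rejection sampling, $O(d)$ frames sampled from fat sets form a configuration with $\by$ with probability $1-o(1)$. This holds even if the sets depend on the earlier samples.

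The following dichotomy is the main step. Either slightly more faces than are needed to span nearly determine $P$, or the family lies in a linear space whose restrictions to faces are as small as possible.

\begin{proposition}\label{prop}
Fix the position of a face of order $f\in\{1,2\}$, and a constant $\phi$. Let $\cF$ be a large family in a linear space $L$. For each $P\in\cF$, let $\cB_P$ be a fat set of good frames, and let $P\in L_P\subseteq L$ with $\dim L_P\leq(\phi+o(1))u$. Then there is a large subfamily, of order $u'$ and with free points $J$, for which one of the following holds.
\begin{enumerate}
\item[(a)] We have $u'=\Omega(u)$. There is a fixed sequence $S$ of $\lceil(1+3\gamma)u'/f\rceil$ faces spanning $V_{u'}$ such that, for each $P$, their frames lie in $\cB_P$ and $\dim L_P(J,S)\leq\gamma u'$.
\item[(b)] For an integer $1\leq e\leq\min\{\phi,2/\gamma\}$, the subfamily lies in a space $L'\subseteq L$ of maps on $V_{u'}$ with $\dim L'=(e+o(1))u'$. For each $P$, we have $\dim L'|_F\leq fe$ for the faces $F$ of a fat subset of $\cB_P$.
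\end{enumerate}
\end{proposition}
\begin{IEEEproof}
We first treat a single $P$. Start with the set $J_0$ of free points, and repeatedly delete any $y$ with $\dim L_P(J_0)y>\phi$. Each deletion lowers $\dim L_P(J_0)$ by at least $\lfloor\phi\rfloor+1$, so $\Omega(u)$ points remain. Fix $\zeta\in(0,1/4)$, and let $D=\lfloor u/M\rfloor$ for a large constant $M=M(\zeta)$. We claim that one of the following holds.
\begin{enumerate}
\item[(a$'$)] For some $J$ of size $D$, a sequence $S$ of $\lceil(1+3\gamma)D/f\rceil$ faces sampled from $\cB_P$ satisfies $\dim L_P(J,S)\leq\gamma D$ with probability at least $1/2$.
\item[(b$'$)] For some $e$ as in (b) and some $J'$ of size $\Omega(u)$, there is a space $L'_P$ with $P\in L'_P\subseteq L_P(J')$ and $\dim L'_P\geq(e-\zeta)|J'|$. Moreover, $\dim L'_P|_F\leq fe$ on a subset $\cB'_P$ of $\cB_P$ of relative measure $\Omega_\zeta(1)$.
\end{enumerate}
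Suppose that (a$'$) fails. Let $J$ and $S$ consist of Poisson numbers of samples from $J_0$ and $\cB_P$, with means $x$ and $z$. For further samples $y$ and $F$, put
\[
\iota(y)=\dim L_P(J\cup\{y\},S)-\dim L_P(J,S),\qquad \rho(F)=\dim L_P(J,S)|_F .
\]
Then $0\leq\iota\leq\phi$ and $1\leq\rho\leq2t$. The function $\Phi(x,z)=\E\dim L_P(J,S)$ satisfies $\partial_x\Phi=\E\iota$ and $\partial_z\Phi=-\E(\rho-1)$. Say that $y$ \emph{raises} $F$ if adding $y$ to $J$ increases $\rho(F)$. The probability of this is at most $\partial_x\E\rho$.

Let $\theta=(1+\gamma)/f$ and $(x,z)=(x_0+\tau,\theta\tau)$, with $x_0$ uniform in $[0,\gamma D/(10t)]$ and $\tau$ uniform in $[0,(1+\gamma)D]$. At $\tau=0$ we have $\Phi\leq t(x_0+t)\leq\gamma D/6$. At the other endpoint we have $\Phi\geq\gamma D/3$, since (a$'$) fails. Integrating in $\tau$, the mean of $\iota-\theta(\rho-1)$ is at least $\gamma/12$. Integrating in $x_0$, the probability of raising is $O(1/D)$.

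By Markov's inequality and the pigeonhole principle, we can fix $J$, $S$, and integers $e,\rho_0$ with $e>\theta(\rho_0-1)$, such that $|J|=O(D)$, raising has probability $O(1/D)$, and each of the events $\iota(y)=e$ and $\rho(F)=\rho_0$ has probability $\Omega(1)$. These constants do not depend on $\zeta$ or $M$.

Choose a random set $J'$ of $RD$ points with $\iota(y)=e$, where $R=R(\zeta)$ is a large constant. This is possible when $M$ is large. Half of the faces with $\rho(F)=\rho_0$ are raised by only an $O(1/D)$ fraction of these points. So for some $J'$, a fraction $2^{-O(R)}$ of them are raised by no point of $J'$. Their frames form $\cB'_P$. Let
\[
L'_P=L_P(J')\cap\sum_{y\in J'}L_P(J\cup\{y\},S).
\]
Evaluation at the points of $J'$ shows that the sum has dimension at least $e|J'|$. Hence $\dim L'_P\geq e|J'|-t|J|\geq(e-\zeta)|J'|$. On $\cB'_P$ we have $\dim L'_P|_F\leq\rho_0$. A map in $L'_P$ is determined by its restrictions to $\lceil(|J'|+t)/f\rceil$ faces in general position, so $\rho_0\geq fe$. Together with $e>\theta(\rho_0-1)$, this gives $\rho_0=fe$ and $e\leq2/\gamma$. The claim follows.

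If, for some fixed $\zeta$, half of $\cF$ satisfies (a$'$), then (R2) and (R3) give (a). Otherwise, let $\zeta\to0$ slowly. We get a large subfamily of order $u'$ satisfying (b$'$), with a common $e$ and fat sets $\cB'_P$. It remains to make $L'_P$ independent of $P$.

Choose $w=o(u')$ with $w/(\zeta u'+1)\to\infty$. Sample $\lfloor(u'-w)/f\rfloor$ faces from $\cB'_P$, and let $L''_P$ consist of the maps in $L'_P$ that vanish on them. It has dimension at least $(e-o(1))w$, and its maps are defined on a quotient of dimension $w+O(1)$. With probability $1-o(1)$, at least half of $\cB'_P$ has $\dim L''_P|_F=fe$. Otherwise, sampling $w/f+O(1)$ faces of smaller rank would give $\dim L''_P\leq(e-1/f)w+O(1)$.

A space of dimension $fe$ is spanned by $fe+1$ random vectors with probability at least $1/2$. So there are $Q_0,\dots,Q_{fe}\in L''_P$ with
\begin{equation}\label{eq:gen}
L'_P|_F=\spn{Q_0|_F,\dots,Q_{fe}|_F}
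\end{equation}
on a fat set $\cB''_P\subseteq\cB'_P$. Fix the sampled faces by (R3). There are then $q^{O(w)}$ choices for the $Q_i$, so we can fix them by (R1). By (R3), also fix $u'/f+O(1)$ faces that span $V_{u'}$ and come from every $\cB''_P$. By~\eqref{eq:gen}, all the spaces $L'_P$ now lie in one space of dimension $eu'+O(1)$, in which each has codimension $o(u')$.

By Cauchy-Schwarz, there is $P_0$ such that $\cB''_P\cap\cB''_{P_0}$ is fat for a large subfamily. By (R1), we may assume that this subfamily lies in one coset $P_1+L'_{P_0}$. Take $L'=L'_{P_0}+\spn{P_1}$. For each $P$ we have $L'=L'_{P_0}+\spn P$, so~\eqref{eq:gen} gives $\dim L'|_F\leq fe$ on $\cB''_P\cap\cB''_{P_0}$.
\end{IEEEproof}

Call $L$ \emph{thin} if the points $x$ with $\dim Lx\leq4/\gamma$ span $V$. The space $L'$ in (b) is thin, and so is every subspace of a thin space.

\begin{lemma}\label{lem:desc}
Let $L$ be thin and $f=1$ in Proposition~\ref{prop}. In case (a), the space $L(J,S)$ has dimension at most $u'+t$, and it takes at most $m^{(\kappa-1+4C\gamma)u'}$ values as $P$ varies. Case (a) is impossible if $O(u)$ forms of bounded degree vanish on $\cF$ and $L_P$ is the common kernel in $L$ of their differentials at $P$. In particular, it is impossible if $L_P=L$.
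\end{lemma}
\begin{IEEEproof}
The dimension bound holds because $S$ spans $V_{u'}$. Start with the space $L(J)$, of dimension at most $4(u'+t)/\gamma$. Reveal the points $Px\in Y$ for $x\in S$ in turn, imposing $Qx\subseteq Px$ each time. If the current space maps $x$ into a proper subspace, there are $\lesssim m^{\kappa-1}$ options by~\eqref{eq:Y}. Otherwise there are $\lesssim m^\kappa$ options, and the dimension drops by $t-1$. The latter happens at most $\gamma u'$ times. This gives the count.

In the last situation, $P$ lies on a component of dimension at most $\gamma u'$ of the variety cut out by the forms in $L(J,S)$. By B\'ezout's inequality, these components have at most $2^{O(u)}q^{\gamma u'}$ rational points. So there are at most $m^{(\kappa-1+5C\gamma+o(1))u'}$ maps, contrary to~\eqref{eq:many}.
\end{IEEEproof}

\subsection{The Case Without a Thin Space}\label{sec:nothin}

Suppose that no large family lies in a thin space. Put $T=q_*m^{-1/(2r)}$. Call an ordered pair $(a,b)$ of marked points on a marked line $\ell\subseteq\F_q^t$ \emph{poor} if $\nu(b\mid a,\ell)>1/T$. For given positions, $a$, and $\ell$, fewer than $T$ points $b$ give a poor pair.

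\begin{lemma}\label{lem:poor}
For some admissible $P$, the good frames whose images have no poor pair have measure at least $1/2$.
\end{lemma}
\begin{IEEEproof}
Suppose not. Then for a large family and fixed positions, the good frames whose image has a poor pair in these positions form sets $\cB_P$ of measure $\Omega(1)$. Discarding part of $\cB_P$, we may assume that it has conditional measure $\Omega(1)$ given any of its lines in this position.

Apply Proposition~\ref{prop} to these lines, with $L_P=L$ the space of all maps. Case (a) must hold. The projective maps induced on the lines of $S$ determine $P$ up to $q^{\gamma u'}$ choices. By~\eqref{eq:many}, the family induces $\gtrsim m^{2\kappa-8C\gamma}$ distinct projective maps on some line $\ell_0\in S$. By~\eqref{eq:lines} and a dyadic decomposition, some line $\ell$, with $Z=|Y\cap\ell|$, is the image of $\gtrsim Z^2m^{1-9C\gamma}$ of them.

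Identify $\ell_0$ and $\ell$ with $\F_q^2$, and let $\sigma$ be uniform on these maps. Each map is determined by the images of the three marked points, which lie in $Y\cap\ell$. So a hypersurface of bounded degree contains $O(Z^2)$ of the maps, and $\sigma$ is diffuse. Let $\alpha=\Lambda(\cdot,\cdot\mid\ell_0)$, and let $\beta$ be $\nu(\cdot,\cdot\mid\ell)$ restricted to poor pairs in $Y$. By (A4), Lemma~\ref{lem:exp} applies to the action on pairs of distinct points. It gives a dense group with $q_0^3\gtrsim Z^2m^{1-9C\gamma}$, and an orbit $O$ in which a fraction $\gtrsim1$ of the pairs are poor and lie in $Y$.

As $|O|=\Omega(q_0^2)$, we get $q_0\lesssim Z$. Hence $q_0\gtrsim m^{1-9C\gamma}$, and so $q_0\geq q_*$. The first points of the pairs in $O$ form an orbit of size $\lesssim Z\leq q_0^{3/2}$. The orbits of $\mathrm{PSL}_2(q_0)$ on the projective line over $\overline\F_q$ have size $q_0+1$ or $\Omega(q_0^2)$, so this orbit has size $q_0+1$. Therefore some $a$ is the first point of $\gtrsim q_0\geq Tm^{1/(2r)}$ poor pairs, a contradiction.
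\end{IEEEproof}

By Lemma~\ref{lem:poor} and (A4), the frames with marked points in $Y$ and no poor pair have $\nu$-measure $\eta\gtrsim1$. Repeatedly delete all such frames with a given $(a,\ell)$ in a given position, whenever their remaining measure is below $c\eta\,\nu(a,\ell)$. For a small constant $c$, a nonempty set $\cG$ survives. In $\cG$, each marked point $a$ on a marked line $\ell$ shares a frame with at least $T'=c\eta T$ other marked points on $\ell$.

Project generically to $\overline\F_q^{\,r+1}$, so that the spans of frames in $\cG$ become hyperplanes and distinct spans remain distinct. Let $\Psi$ be a nonzero form of least degree vanishing on the marked points of $\cG$. By~\eqref{eq:ass}--\eqref{eq:Y}, $\deg\Psi=O(|Y|^{1/r})\lesssim q_*^{1-1/r}$, which is $o(T')$. So $\Psi$ vanishes on all marked lines of $\cG$. Its gradient is nonzero at some marked point. Otherwise the gradient would vanish identically by minimality, and $\Psi$ would be a $p$th power, where $p$ is the characteristic. Call such points smooth.

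At a smooth point, the span of every frame having this marked point is the tangent hyperplane. Fix one such span $U$, and let $X$ be the set of smooth marked points of frames with span $U$. Each point of $X$ lies on $r-1$ lines that span $U$, each containing at least $T'-\deg\Psi\geq T'/2$ points of $X$. Consider a nonzero form on $U$ of least degree vanishing on $X$. If its degree were below $T'/2$, it would vanish on these lines, so its gradient would vanish on $X$, which is impossible as before. Therefore
\[
q_*^{\,r-1}m^{-1/2}\lesssim (T')^{r-1}=O(|X|)\lesssim m^{\kappa-1}\lesssim q/m,
\]
contrary to~\eqref{eq:ass}.

\subsection{The Case of a Thin Space}\label{sec:thin}

Let $K$ be the least integer such that, along some subsequence, a large family lies in a thin space of dimension at most $(K+o(1))u$. Apply Proposition~\ref{prop} to the points $\spn{v_0},\dots,\spn{v_r}$ in turn, with $L_P=L$ and nested fat sets. By Lemma~\ref{lem:desc} and minimality, case (b) occurs each time with $e=K$. We obtain a large family in a thin space $L$ of dimension $(K+o(1))u$. Call a point $x$ \emph{tight} if $\dim Lx\leq K$. Each $P$ has a fat set of good frames in which $v_0,\dots,v_r$ are tight. From now on we work in $V_u$, which is spanned by tight points.

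\begin{lemma}\label{lem:circ}
Every subspace $S_0$ of bounded dimension lies in a subspace $S_0^+$ of dimension $o(u)$ with the following property. If $2\leq j\leq t$, and tight points $x_1,\dots,x_j$ are minimally dependent modulo $S_0^+$, then $Lx_1=\dots=Lx_j$, and this space has dimension $K$.
\end{lemma}
\begin{IEEEproof}
Let $L^S$ consist of the maps in $L$ vanishing on $S$, and put $\Delta(S)=K\dim(V_u/S)-\dim L^S$. Then $\Delta\geq0$ and $\Delta(S_0)=o(u)$. Starting from $S_0$, add at most $t$ tight points to $S$ as long as this decreases $\Delta$. Let $S=S_0^+$ be the result. Adding $x_2,\dots,x_j$ does not decrease $\Delta$, so $L^S\to\bigoplus_{i\geq2}Lx_i$ has rank $(j-1)K$ and is onto. Hence $Lx_1\supseteq\sum_{i\geq2}Lx_i$, and each summand has dimension $K$.
\end{IEEEproof}

By (A5), we may discard the frames whose span does not embed modulo $0^+$. For each remaining frame, the spaces $Lv_i$ all equal one $K$-dimensional space $W'\subseteq\F_q^t$, which we call its \emph{class}. Fix any $P$. In a given class, choose at most $K$ marked points whose images under $P$ span the images of all its marked points. By (A2), each frame of the class lies in the span of these points and $r(K+1)(C+1)$ kernel points. So the class splits into $d^{O(1)}$ \emph{cells}, whose frames span spaces $W$ of dimension bounded independently of $t$. We fix these cells and refer to each by its space $W$. Note that $LW=W'$.

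A \emph{system} consists of a large subfamily of the same order, a subspace $V'$ of dimension $o(u)$ on which all its maps agree, and for each $P$ a set $\cB_P$ of its remaining good frames, of measure $\gtrsim1$. We require that $\overline W=W/(W\cap V')$ has the same dimension $s$ for all cells that occur. Weight $P$ by $\mu^u$ conditioned on the family. Then any set of pairs $(P,B)$ of the system, of weight $\gtrsim1$, contains a subsystem. Systems exist with $V'=0$, and we choose one with $s$ minimal. By (A5), $s\geq r$.

By (R1), we can enlarge $V'$ by $o(u)$ points of $\Sigma$, even if they depend on $P$. So minimality has two consequences for every subsystem.
\begin{enumerate}
\item[(S1)] We may assume that $W\cap\ker P\subseteq V'$. Otherwise, by (A2) and the pigeonhole principle, adding boundedly many kernel points to $V'$ would decrease $s$.
\item[(S2)] For some constant $c>0$, we can fix $\lfloor cu\rfloor$ cells that are independent modulo $V'$ and meet $\cB_P$ for all $P$ in a large subfamily. Indeed, for some $c$ and half of the maps $P$, given any $cu$ cells, at least half of $\cB_P$ lies in cells independent of them modulo $V'$. Otherwise, adding $o(u)$ cells to $V'$ would decrease $s$. Now apply (R3).
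\end{enumerate}
Let $L^*$ consist of the $Q\in L$ with $Q|_{V'}\in\spn{P|_{V'}}$, and put $\overline W'=W'/P(W\cap V')$. Neither depends on $P$. Each $Q\in L^*$ induces a map $\overline Q:\overline W\to\overline W'$, and $\overline P$ is injective by (S1). We now verify the hypotheses of Lemma~\ref{lem:exp} for these maps. Call $(P,W)$ \emph{incident} if $\cB_P$ meets the cell $W$.

\begin{lemma}\label{lem:inv}
After passing to a subsystem, $\dim\overline W'=s$, and each cell has measures $\alpha,\beta$ of mass at most $1$ on the points of $\overline W,\overline W'$, such that $|\supp\beta|\lesssim m^{\kappa-1}$ and $\sum_x\min\{\overline P_*\alpha(x),\beta(x)\}\gtrsim1$ for all incident $P$.
\end{lemma}
\begin{IEEEproof}
We may assume that $\dim PW$ is the same for all incident pairs. Discard from $\cB_P$ the frames whose point $v_0$ lies in $V'$, or in $\spn I^+$ for some set $I$ of at most $t$ kernel points of $P$. These frames have measure $\lesssim1/m$.

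The measures $P_*(\Lambda|_{\cB_P})$ have mass $\gtrsim1$ and are pointwise $\lesssim\nu$. By Cauchy-Schwarz, there is $P_0$ such that $PB\in P_0\cB_{P_0}$ for a set of pairs $(P,B)$ of weight $\gtrsim1$. For these pairs write $PB=P_0B^*$, where $B^*\in\cB_{P_0}$ is chosen as a function of the frame $PB$.

For fixed $B$, the frames $B^*$ belong to at most $K$ classes. Indeed, take $K+1$ of them. The map $P_0$ sends their points $v_0$ into the $K$-dimensional class $W'$ of $B$. By (A2), these points are dependent modulo some $\spn I^+$, and Lemma~\ref{lem:circ} puts two of them in one class. So we can pass to a subsystem in which the cell $W^*$ of $B^*$ depends only on $B$. Then $Pv_0\in W'\cap P_0W^*$, a space that depends only on $B$.

If this space had dimension below $K$ on a subsystem, then (R3), applied to a basis of such points $v_0$, would put a large family in a subspace of $L$ of dimension at most $(K-1)(u+t)$. This is impossible, so we may assume that $P_0W^*=W'$. Thus the common value of $\dim PW$ is $K$, and $\overline P$ is bijective. Also, $B^*$ has the same class as $B$, so $PB$ determines the class of $B$.

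Let $\nu_W$ be the restriction of $\nu$ to the frames $PB$ of the subsystem with $B$ in the class of $W$. We have shown that $\sum_W|\nu_W|\lesssim1$, where $|\cdot|$ denotes mass. Write $\Lambda(W)$ for the measure of the cell. For a suitable $\omega\lesssim1$, we may discard the cells with $|\nu_W|>\omega\Lambda(W)$, and the pairs $(P,W)$ for which $\cB_P$ fills less than $1/\omega$ of the cell. Let $\alpha$ and $\beta$ be the laws of the point $v_0$ in the two quotients, where it is nonzero, under $\Lambda(\cdot\mid W)$ and $\nu_W/(\omega\Lambda(W))$. The claims follow from (A4) and~\eqref{eq:Y}.
\end{IEEEproof}

Weight an incident pair $(P,W)$ by the weight of $P$ times $\Lambda(W)$. Choose bases of $\overline W$ and $\overline W'$, and let $\sigma_W$ be the law of $\overline P\in\PGL_s(\F_q)$ over the maps incident with $W$.

\begin{lemma}\label{lem:diff}
The measures $\sigma_W$ are uniformly diffuse on a set of cells carrying half of the weight of the incident pairs.
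\end{lemma}
\begin{IEEEproof}
Suppose that, on some subsystem, each cell has a nonzero form $\Psi_W$ of bounded degree that vanishes at $\overline P$ for all incident $P$. Take the degree bound to be minimal. We may then assume that the differential of $\Psi_W$ at $\overline P$ is nonzero, since otherwise we could replace $\Psi_W$ by a partial derivative or a $p$th root.

Fix $j=\lfloor cu\rfloor$ cells by (S2), and let $L_P$ be the common kernel in $L^*$ of the $j$ differentials. A map in $L_P$ is determined by its restrictions to $V'$, to these cells, and to at most $u+t-sj$ further tight points. Hence
\begin{equation}\label{eq:drop}
\dim L_P\leq1+j(sK-1)+K(u+t-sj)=(K-c+o(1))u .
\end{equation}
Apply Proposition~\ref{prop} in $L^*$, with $f=1$ and all good frames. Case (a) contradicts Lemma~\ref{lem:desc}, and case (b) contradicts the minimality of $K$. So no such subsystem exists.

Consequently, for each fixed $M$ there is $c_M>0$ such that, for large $m$, the cells in which some hypersurface of degree at most $M$ has measure above $m^{-c_M}$ carry at most a fraction $2^{-M-1}$ of the weight. Discard these cells for all $M$ up to a slowly growing bound.
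\end{IEEEproof}

\begin{IEEEproof}[Completion of the proof of Theorem~\ref{thm}]
Apply Lemma~\ref{lem:exp} to each cell of Lemma~\ref{lem:diff}. The field $\F_q$ has $\lesssim1$ subfields. So we get one subfield $\F_{q_0}$, and a subsystem on which $\overline P$ lies in a coset, depending only on the cell, of a dense group with parameter $q_0$. The orbit in Lemma~\ref{lem:exp} gives
\[
q_0^{\,s-1}\lesssim|\supp\beta|\lesssim m^{\kappa-1}\lesssim q/m,
\]
so $q>q_0^{\,r-1}$. By~\eqref{eq:ass}, it remains to show that $q_0\geq m^{1-\varepsilon}$.

Fix $\lfloor cu\rfloor$ cells by (S2), and let $L_P$ consist of the $Q\in L^*$ with $\overline Q\in\spn{\overline P}$ on each of them. As $s\geq2$, the bound~\eqref{eq:drop} holds again. Apply Proposition~\ref{prop} in $L^*$ with $f=1$. By the minimality of $K$, case (a) occurs. We count the maps in the resulting family.

By Lemma~\ref{lem:desc}, there are at most $m^{(\kappa-1+4C\gamma)u'}$ choices for the space $L^*(J,S)$, and it has dimension at most $u'+t$. Now reveal $\overline P$ up to a scalar on the fixed cells, one at a time. If the current space induces a $\rho$-dimensional space of maps on $\overline W$, then there are $O(q_0^{\rho-1})$ options by Lemma~\ref{lem:cited}-3), and the dimension drops by $\rho-1$. In total there are at most $2^{O(u)}q_0^{u'+t}$ options. What remains is $L_P(J,S)$, which has at most $q^{\gamma u'}$ elements. Comparing with~\eqref{eq:many},
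\[
\kappa\leq\kappa-1+5C\gamma+\log_mq_0+o(1).
\]
Thus $q_0\geq m^{1-\varepsilon}$, which is the final contradiction.
\end{IEEEproof}

\subsection{Consequences}

\begin{corollary}\label{cor:prime}
Fix $r\geq2$, and consider $(n,r,h,\delta,q)$-MR codes with $\delta\geq2$, dimension $k\to\infty$, and $h=(\log k)^{\omega(1)}$. Then $q\geq k^{r-o(1)}$. If $q$ is a prime, or $q=p^j$ with $p$ prime and $j<r$, or $q=2^j$ with $j$ prime, then $q=k^{\omega(1)}$.
\end{corollary}
\begin{IEEEproof}
Apply Theorem~\ref{thm} to any subsequence with $q=k^{O(1)}$. It gives $q\geq q_0^r\geq k^{r-o(1)}$, and the listed fields have no such subfield $\F_{q_0}$.
\end{IEEEproof}

\begin{corollary}\label{cor:length}
Fix $r,\delta\geq2$ and $0<R<1$. Let $m(q)$ be the largest $m$ for which there is an MR code over $\F_q$ with $m$ repair sets and dimension $\lfloor Rmr\rfloor$. Let $q_r$ be the size of the largest subfield over which $\F_q$ has degree at least $r$. Set either quantity to $1$ if there is no such object. Then
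\[
m(q)=q_r\cdot q^{o(1)}\qquad\text{as }q\to\infty\text{ through all prime powers.}
\]
\end{corollary}
\begin{IEEEproof}
Lemma~\ref{lem:mpk} gives $m(q)=\Omega(q_r)$. Conversely, fix $0<\varepsilon<1/2$, and consider a code with $m\geq q^\varepsilon$. For large $q$, Theorem~\ref{thm} gives $m^{1-\varepsilon}\leq q_r$. Hence $m\leq q^2$ and $m\leq q_rq^{2\varepsilon}$.
\end{IEEEproof}

\begin{example}
Let $r=3$, and let $p$ be a large prime. For $q=p$ and $q=p^2$, we have $m(q)=p^{o(1)}$. For $q=p^3$, $p^4$, and $p^5$, we have $m(q)=p^{1+o(1)}$. For $q=p^6$ we have $m(q)=p^{2+o(1)}$, and for $q=p^7$ the value falls back to $p^{1+o(1)}$.
\end{example}

\section{Concluding Remarks}\label{sec:concl}

For fixed locality and many global parities, the length of MR codes is governed by the subfields of the alphabet, and the construction of~\cite{MPK} is optimal over every field up to a factor $q^{o(1)}$. The proof uses only the configuration of Section~\ref{sec:conf}. It therefore applies equally to $\F_q$-linear maximum sum-rank distance codes with blocks of length $r$ over any base field, since each block of a parity-check matrix, together with the zero vector, is a frame of a configuration.

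Some growth of $h$ is necessary in Theorem~\ref{thm}. For constant $r$, $\delta$, and $h$, random global parities give MR codes over every sufficiently large field of size $n^{O(h)}$. Our method says nothing about the best exponent in that regime, which is the one studied in~\cite{CMST}. We have also not obtained an explicit constant $C'$ or an explicit superpolynomial rate. It would be interesting to know whether MR codes of constant rate and locality two need prime fields of exponential size.

\end{document}
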